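\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{egintro}[thmintro]{Example}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}

\title{Weak expectations for C*-algebras with the pure extension property}
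\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a unital separable C*-subalgebra $B\subseteq A$ has the pure extension property if and only if there is exactly one weak expectation $A\to B^{**}$. In particular, nuclearity passes to such subalgebras. We also obtain an intrinsic form of this result: a bounded continuous function on the pure states of $B$ which respects all finite convex relations respects all barycentric ones. As an application, whenever a countable group acts on a compact space $Y$ without invariant probability measures, one of its irreducible tempered representations admits two different equivariant unital completely positive maps from $C(Y)$.
\end{abstract}
\maketitle

\section{Introduction}

Unique extension of pure states was first studied systematically by Kadison and Singer \cite{KS}, whose question on the diagonal of $\cB(\ell^2)$ was answered in \cite{MSS}. The condition has since become a standard measure of how tightly a C*-algebra sits inside a larger one (see \cite{And,BC}), and it underlies the theory of C*-diagonals \cite{Kum}.

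\begin{df}[Pure Extension Property]
A unital C*-subalgebra $B\subseteq A$ has the \emph{pure extension property} if every pure state $\chi$ of $B$ has exactly one state extension $\widehat\chi$ to $A$.
\end{df}

Much of the usefulness of this property for \emph{abelian} subalgebras comes from the fact that the extensions $\widehat\chi$ assemble into a conditional expectation $A\to B$ (\cite{ABG}). For general subalgebras this fails (see \cite{Arc} and Example~\ref{eg:sharp}), and the natural substitute is the following.

\begin{df}[Weak Expectation]
A \emph{weak expectation} for $B\subseteq A$ is a unital completely positive map $\Theta\colon A\to B^{**}$ which restricts to the identity on $B$.
\end{df}

Bunce and Chu \cite{BC} characterized the pure extension property by means of weak expectations onto the \emph{atomic part} of $B^{**}$. This leaves the question of whether it yields a weak expectation onto all of $B^{**}$. The answer is positive when $B$ is nuclear, simply because $B^{**}$ is then injective, but to our knowledge the general case has remained open. We show here that the answer is positive for every separable $B$. Both definitions above make sense when $A$ is only an operator system, and we work in this generality.

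\begin{thmintro}\label{thm:main}
Let $B$ be a unital separable C*-algebra, and let $A$ be a C*-algebra or an operator system containing $B$ unitally. The following are equivalent:
\begin{enumerate}
\item $B$ has the pure extension property in $A$,
\item there is exactly one weak expectation $\Theta\colon A\to B^{**}$.
\end{enumerate}
In this case, if $\mu$ is a Borel probability measure on the pure state space $P(B)$ with barycenter $\psi$, then
\begin{equation}\label{eq:bary}
\psi(\Theta(a))=\int_{P(B)}\widehat\chi(a)\,d\mu(\chi)\qquad\text{for all }a\in A.
\end{equation}
\end{thmintro}

The question originates in Sakai's work \cite{Sak} on Kaplansky's Stone--Weierstrass conjecture \cite{Kap}, where the existence of an expectation is an additional hypothesis; see also \cite{AB,Lon,Po84}. It is a strengthening of the separable case of that conjecture. Indeed, if $B$ separates the pure states of a separable C*-algebra $A$, then these are exactly the states $\widehat\chi$, so \eqref{eq:bary} and Choquet's theorem show that $B$ separates all states. Our concern is the general situation, in which pure states of $A$ need not restrict to pure states, irreducible representations of $B$ need not extend to representations on the same space, and $B$ is typically a proper subalgebra. The following consequence has content only in that situation.

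\begin{corintro}\label{cor:nuclear}
Let $B$ be a unital separable C*-subalgebra of a C*-algebra $A$ with the pure extension property. Then $B\otimes_{\max}C\to A\otimes_{\max}C$ is injective for every C*-algebra $C$. If $A$ is nuclear, or has the weak expectation property, then the same is true of $B$.
\end{corintro}

The passage to operator systems allows us to remove the ambient algebra from the statement altogether.

\begin{thmintro}\label{thm:intrinsic}
Let $B$ be a unital separable C*-algebra and let $f\colon P(B)\to\R$ be bounded and continuous. Suppose that $\int f\,d\mu$ depends only on the barycenter of $\mu$, as $\mu$ ranges over the finitely supported probability measures on $P(B)$. Then the same holds as $\mu$ ranges over all Borel probability measures on $P(B)$.
\end{thmintro}

Our argument loosely resembles the construction of Gardella, Kranz and Vaccaro \cite{GKV}. There, each generator of an action of a free group is composed with an approximately inner automorphism supplied by \cite{KOS}. The traces do not detect this change, but the new action fixes a pure state, and this state obstructs amenability. We work in the commutant of a representation $\pi$ of $B$. The pure extension property provides an extension $\Phi$ of $\pi$ to $A$, and we must show that $\Phi$ commutes with each unitary $v\in\pi(B)'$. We replace $v$ by $w=uv$, where $u$ is a random perturbation which $\Phi$ does not detect on average, and which forces the approximate eigenvectors of $w$ to define almost pure states of $B$. If $\Phi$ does not commute with $v$, then the forward and backward orbits of $w$ extend these states in different ways, and a Baire category argument produces a pure state with two extensions. The theorem of \cite{KOS} is not itself used; our tool is asymptotic freeness.

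Several other ingredients have precedents. Lemma~\ref{lma:sakai} is Sakai's argument. Taking powers of $uv$ for a generic $u$ goes back to Popa's work on derivations into the compact operators \cite{Po87}. Lemma~\ref{lma:transfer} is a variant of the free independence theorems of \cite{Po95,HI}, and we derive it from a central limit theorem in the style of \cite{Spe}. The auxiliary space in Lemma~\ref{lma:battery} comes from Takesaki's crossed product, and is used like the energy reservoir of \cite{Abe}. For representations of type $\mathrm{III}_1$, and only for those, we rely on the recent solution of Connes' bicentralizer problem by Houdayer and Marrakchi \cite{HM} (see also \cite{Zho}).

We also give an application to dynamics. For free groups acting on their boundary, the phenomenon below is known from explicit examples under the name of \emph{duplicity} (see \cite{HKS}). Our statement applies to every countable non-amenable group.

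\begin{corintro}\label{cor:groups}
Let a countable group $G$ act on a compact Hausdorff space $Y$ with no invariant probability measure. Then there are an irreducible representation $\pi\colon C^*_r(G)\to\cB(H)$ and two different unital completely positive maps $C(Y)\to\cB(H)$ which are equivariant for $\mathrm{Ad}\,\pi$.
\end{corintro}

Finally, two obvious attempts at improving Theorem~\ref{thm:main} fail for elementary reasons.

\begin{egintro}\label{eg:sharp}
There is a unital separable inclusion with the pure extension property which admits no conditional expectation. There is also one for which some factor state of the subalgebra has more than one extension.
\end{egintro}

Separability of $B$ is used both for disintegration and for the category argument, and we make no claim without it.

\section{Preliminaries}

Throughout, $B$ is a unital separable C*-algebra and $A\supseteq B$ is an operator system. That is, $B\subseteq A\subseteq\cB(H_0)$, where $B$ is a C*-subalgebra containing the identity and $A$ is a closed self-adjoint subspace. Representations are unital, and inner products are linear in the first variable. An \emph{extension} of a representation $\pi\colon B\to\cB(H)$ is a unital completely positive map $A\to\cB(H)$ which agrees with $\pi$ on $B$. If $x$ is an operator on $H$, we also write $x$ for $x\otimes1$ on $H\otimes K$, and similarly for operators on $K$.

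We refer to \cite{Tak} for direct integrals and modular theory. For a faithful normal state $\varphi$ on a von Neumann algebra $M$, we denote by $\sigma$ its modular group and by $M_\varphi$ its centralizer. The following collects the structure theory that we need.

\begin{thm}\label{thm:structure}
Let $M$ be a factor with separable predual.
\begin{enumerate}
\item If $M$ has type $\mathrm{III}_\lambda$ with $0<\lambda\le1$, then it has a faithful normal state $\varphi$ with $M_\varphi'\cap M=\C$.
\item If $\varphi$ is a faithful normal state with $M_\varphi'\cap M=\C$, then $M_\varphi$ contains a maximal abelian subalgebra of $M$.
\item If $M$ has type $\mathrm{III}_0$, then it is generated by a type $\mathrm{II}_\infty$ subalgebra $Q$ with $Z(Q)'\cap M=Q$ and a unitary normalizing $Q$.
\end{enumerate}
\end{thm}

Item (1) for $\lambda<1$ and item (3) are part of Connes' discrete decompositions \cite{Con}. For $\lambda=1$, item (1) is equivalent to triviality of the bicentralizer by \cite[Theorem 3.1]{Haa}, and the bicentralizer is trivial by \cite[Theorem C]{HM}. Item (2) is \cite[Theorem 3.2]{Po81}.

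We use the following facts about a metrizable compact convex set (see \cite{Alf}). Its extreme boundary is a Baire space. The sets $\{h>0\}$, with $h$ continuous and affine, which contain a given extreme point form a neighborhood basis at that point. An upper semicontinuous concave function is the infimum of its continuous affine majorants, so it is non-negative as soon as it is non-negative on the extreme boundary.

For a positive functional $\psi$ on $B$ and a self-adjoint $b\in B$, we set
\[
I_b(\psi)=\inf_{t\in\R}\ \max\{g(b-t1)\colon g=g^*\in B^*,\ -\psi\le g\le\psi\}.
\]
This is non-negative, and positively homogeneous in $\psi$ and in $b$. It is concave and upper semicontinuous on the state space, because the pairs $(\psi,g)$ with $\psi$ a state and $-\psi\le g\le\psi$ form a compact convex set. If $\psi$ is a state with $I_b(\psi)=0$, then $g(b)=\psi(b)g(1)$ whenever $0\le g\le\psi$. Hence $\psi$ is pure if this holds for a dense set of $b$. For a vector $\eta$ in a representation $\pi$, we write $I_b(\eta)$ for the value of $I_b$ at $\ip{\pi(\cdot)\eta}{\eta}$. By the Radon--Nikodym theorem, for every $t\in\R$ we have
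\begin{equation}\label{eq:RN}
I_b(\eta)\le\max\{|\ip{m(\pi(b)-t)\eta}{\eta}|\colon m\in\pi(B)',\ \|m\|\le1\}.
\end{equation}

We close this section with the model in which our computations take place. Let $M\subseteq\cB(H)$ be a von Neumann algebra and let $\xi\in H$ be a unit vector. Let $\varphi$ be its vector state on $M$, and set $H_\varphi=\overline{M\xi}$ and
\[
\cF=\bigoplus_{j\ge0}H_\varphi^{\otimes j}\otimes H.
\]
We identify $H$ with the summand $j=0$. The algebra $M$ acts on the first leg of each summand. For $T\in\cB(H)$, let $\widetilde T$ be $T$ acting on the last leg. Define an isometry $\ell$ by $\ell\zeta=\xi\otimes\zeta$. Then $\widetilde T$ commutes with $\ell$ and $\ell^*$, and
\begin{equation}\label{eq:fock}
\ell^*x'\widetilde Tx\ell=\varphi(x'x)\widetilde T\qquad\text{for all }x,x'\in M.
\end{equation}
Let $F\colon\R\to\mathbb T$ be $\exp(2\pi i\,\cdot)$ composed with the distribution function of the standard semicircle law. It is continuous and equals $1$ outside $[-2,2]$. Set $\mathsf s=\ell+\ell^*$ and $\su=F(\mathsf s)$.

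Write $\cF^\circ=\ker\ell^*$, which contains $H$. In the Wold decomposition $\cF\cong\ell^2(\N)\otimes\cF^\circ$, the operator $\mathsf s$ acts on the first factor, and is semicircular at the first basis vector. Since $F$ maps the semicircle law to Haar measure, the spaces $\su^k\cF^\circ$, for $k\in\mathbb Z$, are mutually orthogonal. Thus
\[
\cF_\pm=\bigoplus_{k\ge1}\su^{\pm k}\cF^\circ
\]
are orthogonal subspaces of $\ell\cF$. For $x\in M$, the operator $x-\varphi(x)$ maps $\ell\cF$ into $\cF^\circ$, and therefore
\begin{equation}\label{eq:invariant}
\su M\cF_+\subseteq\cF_+\qquad\text{and}\qquad\su^*M\cF_-\subseteq\cF_-.
\end{equation}
Let $\cZ\subseteq\cF^\circ$ be the closed span of $H$ and the vectors $x\zeta$ with $x\in\ker\varphi$ and $\zeta\in\cF_-$. Given a Hilbert space $K$ and a unitary $V\in M\ovt\cB(K)$, define $\cE_V\colon\cB(K)\to\cB(K)$ by $\cE_V(g)=(\varphi\otimes\id)(V^*(1\otimes g)V)$.

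\begin{lma}\label{lma:model}
Set $\sw=\su V$, acting on $\cF\otimes K$.
\begin{enumerate}
\item For $j\ge0$ we have $\su^*\sw^{-j}(H\otimes K)\subseteq\cF_-\otimes K$. Moreover, $\|x\zeta\|=\|x\xi\|\|\zeta\|$ for $x\in M$ and $\zeta\in\cF_-$.
\item The spaces $\sw^j\su(\cZ\otimes K)$, for $j\ge0$, are mutually orthogonal.
\item For $\zeta\in H\otimes K$, $T\in\cB(H)$, $g\in\cB(K)$ and $j\ge0$, we have
\begin{align*}
\ip{(\widetilde T\otimes g)\sw^j\su\zeta}{\sw^j\su\zeta}&=\ip{(T\otimes\cE_V^j(g))\zeta}{\zeta},\\
\ip{\widetilde T\sw^{-j}\zeta}{\sw^{-j}\zeta}&=\ip{T\zeta}{\zeta}.
\end{align*}
\end{enumerate}
\end{lma}

\begin{proof}
(1) follows from \eqref{eq:invariant} and \eqref{eq:fock}.

(2) By \eqref{eq:invariant} we have $\sw^j\su(\cZ\otimes K)\subseteq\cF_+\otimes K$. Now $M\cF_+$ is orthogonal to $H$, and by \eqref{eq:fock} it is orthogonal to $M\cF_-$. Hence it is orthogonal to $\cZ$. For $j\ge1$ and $\zeta,\zeta'\in\cZ\otimes K$, we get $\ip{\sw^j\su\zeta}{\su\zeta'}=\ip{V\sw^{j-1}\su\zeta}{\zeta'}=0$.

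(3) The operator $\widetilde T\otimes g$ commutes with $\su$. By \eqref{eq:fock}, the compression of $V^*(\widetilde T\otimes g)V$ to $\ell\cF\otimes K$ agrees with that of $\widetilde T\otimes\cE_V(g)$, and the compression of $V\widetilde TV^*$ agrees with that of $\widetilde T$. Both $\sw^j\su\zeta$ and $\su^*\sw^{-j}\zeta$ lie in $\ell\cF\otimes K$, so the two formulas follow by induction on $j$.
\end{proof}

\section{Results and Examples}

In this section we first treat a single factor representation, and then deduce the results of the introduction. Up to and including Proposition~\ref{prop:factor}, we assume that $A$ is separable and that $B$ has the pure extension property in $A$.

\begin{lma}\label{lma:sakai}
Let $\pi$ be a representation of $B$ on a separable Hilbert space, and let $D\subseteq\pi(B)'$ be maximal abelian. Then $\pi$ has exactly one extension $\Phi_D$ with range in $D'$.
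\end{lma}

\begin{proof}
Existence follows from Arveson's extension theorem, since $D'$ is injective. An irreducible representation has only one extension, because all its vector states are pure. Disintegrate $\pi=\int^\oplus\pi_t$ over $D$, so that almost every $\pi_t$ is irreducible. As $A$ is separable, any extension with range in $D'$ is a direct integral of extensions of the $\pi_t$. It is therefore unique.
\end{proof}

We now fix a representation $\pi\colon B\to\cB(H)$ on a separable space such that $M=\pi(B)'$ is a factor of type $\mathrm{II}_1$ or $\mathrm{III}$. We assume given a unit vector $\xi$ whose state $\varphi$ on $M$ is faithful, satisfies $M_\varphi'\cap M=\C$, and is the trace if $M$ has type $\mathrm{II}_1$. Using Theorem~\ref{thm:structure}, choose $D\subseteq M_\varphi$ maximal abelian in $M$, and set $\Phi=\Phi_D$. Our goal is to show that $\Phi(A)$ commutes with $M$. We write $\EE$ for expectation, and begin by constructing the perturbations.

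\begin{lma}\label{lma:mixing}
There are random unitaries $U_n\in M_\varphi$, with laws invariant under inversion and under multiplication by scalars of modulus one, such that:
\begin{enumerate}
\item $\EE[U_n^*m'\Phi(a)mU_n]\to\varphi(m'm)\Phi(a)$ weakly, for all $m,m'\in M$ and $a\in A$,
\item $\EE|\ip{U_n\zeta}{\zeta'}|^2\to0$ for all $\zeta,\zeta'\in H$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $(D_n)$ be an increasing sequence of finite-dimensional unital subalgebras generating $D$, and let $(x_k)$ be a sequence in $M$ such that $(x_k\xi)$ is dense in $H_\varphi$. Let $c,c'$ be uniformly distributed among the self-adjoint unitaries of $D_n$.

The unitary group of $M_\varphi$ acts unitarily on $H_\varphi$ by $x\xi\mapsto yxy^*\xi$. The projection of $x\xi$ onto the fixed vectors lies in the closed convex hull of its orbit. It thus has the form $x_0\xi$ with $x_0\in M_\varphi'\cap M$, which forces $x_0=\varphi(x)$. By the mean ergodic theorem, this projection is a strong limit of convex combinations $S$ of group elements, and then also of the corresponding $S^*S$. There is therefore a finitely-valued random unitary $y\in M_\varphi$, with inversion-invariant law and independent of $c$, such that
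\[
\|\EE[y^*cx_kcy]\xi-\varphi(x_k)\xi\|\le1/n\qquad\text{for }k\le n.
\]
Set $U_n=zcyc'$, where $z$ is uniform on $\mathbb T$ and the four variables are independent. Then $\EE[U_n^*xU_n]\xi\to\varphi(x)\xi$ for all $x\in M$. As $\xi$ is separating for $M$, we get $\EE[U_n^*xU_n]\to\varphi(x)$ strongly.

For $m\ne0$, consider the completely positive maps $a\mapsto\EE[U_n^*m^*\Phi(a)mU_n]$. The range of the $n$-th map commutes with $D_n$. Any point-weak cluster point thus has range in $D'$, and it restricts to $\varphi(m^*m)\pi$ on $B$. By Lemma~\ref{lma:sakai} it equals $\varphi(m^*m)\Phi$, and (1) follows by polarization.

Averaging over $c'$ gives $\EE|\ip{U_n\zeta}{\zeta'}|^2\le\max_p\|p\zeta\|^2\|\zeta'\|^2$, where $p$ runs over the minimal projections of $D_n$. This tends to zero because $D$ is diffuse.
\end{proof}

Lemma~\ref{lma:mixing} only controls words in which $U_n$ and $U_n^*$ appear once. A central limit theorem removes this restriction.

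\begin{lma}\label{lma:transfer}
There are random unitaries $u_\lambda\in M_\varphi$, indexed by a set with an ultrafilter $\omega$, with the following property. Let $K$ be a Hilbert space, and let $W,W'$ be noncommutative polynomials in $u,u^*$ with coefficients in $M\ovt\cB(K)$. Then for all $a\in A$ and $\zeta,\zeta'\in H\otimes K$,
\[
\lim_{\lambda\to\omega}\EE\ip{\Phi(a)W(u_\lambda)\zeta}{W'(u_\lambda)\zeta'}=\ip{\widetilde{\Phi(a)}W(\su)\zeta}{W'(\su)\zeta'}.
\]
\end{lma}

\begin{proof}
For $\lambda=(n_1,\dots,n_N)$, let $g_1,\dots,g_N$ be independent, with $g_k$ distributed as $U_{n_k}$, and set
\[
s_\lambda=(2N)^{-1/2}\sum_{k=1}^N(g_k+g_k^*),\qquad u_\lambda=F(s_\lambda).
\]
Let $\omega$ be the ultrafilter defined by the iterated limit $\lim_N\lim_{n_1}\cdots\lim_{n_N}$, each taken along a fixed free ultrafilter on $\N$.

We first compute the limit of
\begin{equation}\label{eq:moment}
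\EE\ip{m_0s_\lambda m_1\cdots s_\lambda m_r\zeta}{\zeta'},\qquad\zeta,\zeta'\in H,
\end{equation}
where one coefficient has the form $m'\Phi(a)m$ with $m,m'\in M$, and all others lie in $M$. Expand each $s_\lambda$. By invariance under scalars, a term vanishes unless each $g_k$ occurs as often as $g_k^*$. There are $O(N^{r/2-1})$ such terms in which some index occurs at least four times, so these are negligible. Each remaining term is given by a pairing of the $r$ positions, an injective labeling of the pairs, and a choice of starred position in each pair.

Fix such a term, and take the limits in the prescribed order, using bounded convergence for the variables not yet treated. At each stage we have a product of matrix coefficients, in which each remaining variable occurs twice. If the two occurrences of the current variable lie in different factors, the limit is zero by Lemma~\ref{lma:mixing}(2). If they lie in the same factor, then Lemma~\ref{lma:mixing}(1) applies. The subword that they enclose, with $\Phi(a)$ deleted, becomes the argument of a new factor $\varphi(\cdot)=\ip{\cdot\,\xi}{\xi}$, and $\Phi(a)$ stays in the old factor.

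If two pairs cross, treating one of them separates the other, so the limit is zero. If the pairing is non-crossing, its arcs divide the coefficients into regions. Each inner region contributes $\varphi$ of the ordered product of its coefficients, and $\Phi(a)$ is moved to the outer region. This value is independent of the labeling and of the starred positions. Hence \eqref{eq:moment} converges to the sum of these values over all non-crossing pairings. By \eqref{eq:fock} and $\ell^*H=0$, this sum is the corresponding moment of $\mathsf s=\ell+\ell^*$, with $\widetilde{\Phi(a)}$ in place of $\Phi(a)$.

The vectors $m_0\mathsf sm_1\cdots\mathsf sm_r\zeta$, with $m_i\in M$ and $\zeta\in H$, span a dense subspace $\cF_0$ of $\cF$. Replacing $\mathsf s$ by $s_\lambda$ therefore defines an isometry $\iota$ from $\cF$ into the Hilbert space ultraproduct of the spaces of square-integrable random vectors in $H$. It intertwines the actions of $M$, and satisfies $\iota^*\Phi(a)\iota=\widetilde{\Phi(a)}$. The resolvents $(s_\lambda\pm i)^{-1}$ define contractions on the ultraproduct. They send $\iota((\mathsf s\pm i)\theta)$ to $\iota(\theta)$ for $\theta\in\cF_0$, and $(\mathsf s\pm i)\cF_0$ is dense. So $\iota$ intertwines the resolvents. Since $F-1\in C_0(\R)$, it also intertwines $\su$ with $(u_\lambda)$.

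Finally, $\iota$ induces an isometry $\iota_K$ from $\cF\otimes K$ into the analogous ultraproduct for $H\otimes K$. For a unitary $V\in M\ovt\cB(K)$, comparing matrix entries gives $\iota_K^*V\iota_K=V$. This compression is unitary, so $V\iota_K=\iota_KV$. Thus $\iota_K$ intertwines all of $M\ovt\cB(K)$, and the statement follows.
\end{proof}

We will need the unitary that we perturb to be compatible with the modular group. The next lemma arranges this at the cost of an auxiliary space $K$. Its last item says that $j$ applications of $V$ only explore about $\sqrt j$ dimensions of $K$.

\begin{lma}\label{lma:battery}
Let $v\in M$ be a unitary, let $\eta\in H$ be a unit vector and let $\varepsilon>0$. There are a separable Hilbert space $K$, a bounded self-adjoint operator $E$ on $K$, unit vectors $\beta_0,\beta\in K$, a unitary $V\in M\ovt\cB(K)$, projections $p_n\in\cB(K)$ of rank at most $n$, and a constant $C$, such that:
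\begin{enumerate}
\item $(\sigma_t\otimes\id)(V)=e^{itE}Ve^{-itE}$ for all $t\in\R$,
\item $\|V(\eta\otimes\beta_0)-v\eta\otimes\beta\|<\varepsilon$,
\item $\ip{\cE_V^j(1-p_n)\beta}{\beta}\le C(j+1)/n^2$ for all $j\ge0$ and $n\ge1$.
\end{enumerate}
If $M$ has type $\mathrm{II}_1$, one can take $K=\C$.
\end{lma}

\begin{proof}
In type $\mathrm{II}_1$, take $K=\C$, $E=0$, $V=v$ and $p_n=1$. In general, let $E$ be multiplication by the variable on $L^2(\R)$, and let $T$ be $i$ times differentiation. Then $e^{-itE}Te^{itE}=T-t$, and $[T,f(E)]=if'(E)$ for bounded Lipschitz functions $f$. Let $\mathcal Q\subseteq M\ovt\cB(L^2(\R))$ be the fixed point algebra of the action $\sigma_t\otimes\mathrm{Ad}\,e^{-itE}$. It contains the bounded functions of $E$.

Write $v=e^{ih}$ with $h=h^*\in M$. Let $\widehat h$ be the operator which, in the spectral representation of $T$, is multiplication by $t\mapsto\sigma_t(h)$. Then $\widehat h$ belongs to $\mathcal Q$ and commutes with $T$. Choose a unit vector $\beta\in C_c^\infty(\R)$ whose spectral measure for $T$ is so concentrated near zero that
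\[
\|e^{i\widehat h}(\eta\otimes\beta)-v\eta\otimes\beta\|<\varepsilon.
\]
For $R>1$, let $f$ be the piecewise linear function equal to $1$ on $[-R+1,R-1]$ and to $0$ outside $[-R,R]$. Set
\[
V_0=\exp\big(if(E)\widehat hf(E)\big)\in\mathcal Q.
\]
As $R\to\infty$, this converges strongly to $e^{i\widehat h}$. Fix $R$ such that $\beta\in K:=L^2[-R,R]$ and $\|V_0(\eta\otimes\beta)-v\eta\otimes\beta\|<\varepsilon$.

The operator $f(E)\widehat hf(E)$ preserves the domain of $T$, and its commutator with $T$ is a bounded element of $\mathcal Q$. Expanding the exponential, we get $V_0^*TV_0=T+d_0$ for a bounded self-adjoint $d_0\in\mathcal Q$. The operator $(\varphi\otimes\id)(d_0)$ commutes with all $e^{itE}$, so it equals $g(E)$ for a real function $g\in L^\infty(\R)$. Let $G$ be a primitive of $g$, and set $V=V_0e^{iG(E)}$ and $\beta_0=e^{-iG(E)}\beta$. Then
\[
V^*TV=T+d,\qquad d=e^{-iG(E)}d_0e^{iG(E)}-g(E),\qquad(\varphi\otimes\id)(d)=0.
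\]
The space $H\otimes K$ reduces $V$ and $E$, and their restrictions satisfy (1) and (2).

For $\gamma\in K$ in the domain of $T$, the cross term in $\|(T+d)(\xi\otimes\gamma)\|^2$ vanishes, so
\begin{equation}\label{eq:diffusion}
\|TV(\xi\otimes\gamma)\|^2\le\|T\gamma\|^2+\|d\|^2\|\gamma\|^2.
\end{equation}
The intersection of $K$ with the domain of $T$ is the Sobolev space $H^1_0[-R,R]$. Let $(e_k)_{k\ge1}$ be the sine basis of $K$, and for a positive trace class operator $\varrho$ on $K$ set
\[
\nu(\varrho)=\sum_k(\pi k/2R)^2\ip{\varrho e_k}{e_k}.
\]
If $\varrho$ is the reduced density of a vector $\theta\in H\otimes K$, then $\nu(\varrho)=\|T\theta\|^2$. Let $\varrho_j$ be the density of the state $\ip{\cE_V^j(\cdot)\beta}{\beta}$. Applying \eqref{eq:diffusion} to the eigenvectors of $\varrho_j$ gives $\nu(\varrho_{j+1})\le\nu(\varrho_j)+\|d\|^2$. Hence $\nu(\varrho_j)\le\|T\beta\|^2+j\|d\|^2$, and (3) holds with $p_n$ the projection onto the span of $e_1,\dots,e_n$.
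\end{proof}

We can now carry out the perturbation. Informally, the next result says that the pair of vectors $(\eta,v\eta)$ can be approximately split into pairs whose common state on $B$ is almost pure.

\begin{prop}\label{prop:purify}
Let $a_1,a_2\in A$ and $b\in B$ be self-adjoint. Suppose that
\begin{equation}\label{eq:hyp}
\ip{\Phi(a_1)\eta}{\eta}+\ip{\Phi(a_2)v\eta}{v\eta}\le I_b(\eta)
\end{equation}
for all $\eta\in H$ and all unitaries $v\in M$. Then the left-hand side of \eqref{eq:hyp} is at most $0$ for all such $\eta$ and $v$.
\end{prop}

\begin{proof}
By scaling, assume that $\|b\|\le1$. Fix a unit vector $\eta$, a unitary $v$ and $\varepsilon>0$, and apply Lemma~\ref{lma:battery}.

\emph{Step 1: the hypothesis holds on $H\otimes K$.} We claim that \eqref{eq:hyp} holds for all $\theta\in H\otimes K$ and all unitaries $v'\in M\ovt\cB(K)$. This is trivial if $K=\C$. Otherwise $M$ has type $\mathrm{III}$, so there is a unitary $S\colon H\otimes K\to H$ intertwining $\pi\otimes1$ with $\pi$. Apply \eqref{eq:hyp} to the vector $SU_n\theta$, which has the same state on $B$ as $\theta$, and to the unitary $SU_nv'U_n^*S^*\in M$. The entries $S_k\in M$ of $S$ satisfy $S_k^*S_l=\delta_{kl}$. Thus Lemma~\ref{lma:mixing}(1) gives $\EE[U_n^*S^*\Phi(a)SU_n]\to\Phi(a)\otimes1$ weakly, and the claim follows.

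\emph{Step 2: splitting the pair.} Fix integers $L,n,r\ge1$. Write $u=u_\lambda$ for the random unitary of Lemma~\ref{lma:transfer}, write $\lim$ for the limit along $\omega$, and set $w=uV$. For $\alpha\in\frac{2\pi}L\{0,\dots,L-1\}$, define
\[
f_\alpha=\frac1L\sum_{j=0}^{L-1}e^{-ij\alpha}w^j.
\]
For every operator $T$ we have
\begin{equation}\label{eq:parseval}
\sum_\alpha f_\alpha^*Tf_\alpha=\frac1L\sum_{j=0}^{L-1}w^{-j}Tw^j.
\end{equation}
Put $\theta=\eta\otimes\beta_0$, $\eta_\alpha^+=f_\alpha w\theta$ and $\eta_\alpha^-=f_\alpha w^{-L}\theta$. Since $\eta_\alpha^+=w^{L+1}\eta_\alpha^-$, Step 1 gives
\begin{equation}\label{eq:summed}
\sum_\alpha\big(\ip{\Phi(a_1)\eta_\alpha^-}{\eta_\alpha^-}+\ip{\Phi(a_2)\eta_\alpha^+}{\eta_\alpha^+}\big)\le\sum_\alpha I_b(\eta_\alpha^+).
\end{equation}
By \eqref{eq:parseval}, the left-hand side is an average of terms involving the vectors $w^{-j}\theta$ for $1\le j\le L$, and $w^juV\theta$ for $0\le j<L$. By Lemmas~\ref{lma:transfer} and~\ref{lma:model}(3), its expectation converges to
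\begin{equation}\label{eq:lhs}
\ip{\Phi(a_1)\eta}{\eta}+\ip{\Phi(a_2)V\theta}{V\theta}.
\end{equation}
This differs from the left-hand side of \eqref{eq:hyp} by at most $2\|a_2\|\varepsilon$.

\emph{Step 3: localization.} We now bound the right-hand side of \eqref{eq:summed}. Set $\zeta=v\eta$ and $b_0=\pi(b)-\ip{\pi(b)\zeta}{\zeta}$, so that $\|b_0\|\le2$. The normal functional $\rho(y)=\ip{yb_0\zeta}{\zeta}$ on $M$ vanishes at $1$. Hence there is $x\in M$ with
\[
\varphi(x)=0\qquad\text{and}\qquad\|\rho-\varphi(\,\cdot\,x)\|<\varepsilon.
\]
Note that $x$ does not depend on $L$, $n$, $r$ or $\lambda$.

Let $X_\alpha=f_\alpha u$, define $Y_\alpha\colon H\to H\otimes K$ by $Y_\alpha\zeta'=X_\alpha(\zeta'\otimes\beta)$, and set $\eta_\alpha=Y_\alpha\zeta$. We have $\sum_\alpha X_\alpha^*X_\alpha=1$ and $\eta_\alpha^+=X_\alpha V\theta$, so $\sum_\alpha\|\eta_\alpha^+-\eta_\alpha\|^2<\varepsilon^2$. By \eqref{eq:RN} and the Cauchy--Schwarz inequality, there are contractions $m_\alpha\in M\ovt\cB(K)$ with
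\[
\sum_\alpha I_b(\eta_\alpha^+)\le4\varepsilon+\Big|\sum_\alpha\ip{m_\alpha b_0\eta_\alpha}{\eta_\alpha}\Big|.
\]

Let $q_\alpha$ be the spectral projection of $w$ for the closed arc of radius $2\pi r/L$ around $e^{i\alpha}$. At arc distance $\delta$ from $e^{i\alpha}$, the polynomial defining $f_\alpha$ has modulus at most $\pi/(L\delta)$. It follows that
\[
\sum_\alpha q_\alpha\le2r+1\qquad\text{and}\qquad\sum_\alpha(1-q_\alpha)f_\alpha^*f_\alpha\le\frac12\sum_{k\ge r}k^{-2}\le\frac1r.
\]
Write $p=p_n$ and $\kappa=\sum_\alpha\|(1-p)\eta_\alpha\|^2$. By \eqref{eq:parseval} and Lemmas~\ref{lma:transfer}, \ref{lma:model}(3) and~\ref{lma:battery}(3), we have
\begin{equation}\label{eq:kappa}
\lim\EE\kappa\le CL/n^2.
\end{equation}
Set $m_\alpha'=pq_\alpha m_\alpha p$. Since $b_0$ commutes with $p$,
\[
|\ip{(m_\alpha-m_\alpha')b_0\eta_\alpha}{\eta_\alpha}|\le2\|\eta_\alpha\|\big(2\|(1-p)\eta_\alpha\|+\|(1-q_\alpha)\eta_\alpha\|\big).
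\]
Moreover $\ip{m_\alpha'b_0\eta_\alpha}{\eta_\alpha}=\rho(Y_\alpha^*m_\alpha'Y_\alpha)$, and $\sum_\alpha Y_\alpha^*m_\alpha'Y_\alpha$ is a contraction in $M$. Altogether,
\begin{equation}\label{eq:local}
\sum_\alpha I_b(\eta_\alpha^+)\le5\varepsilon+4\kappa^{1/2}+2r^{-1/2}+\sum_\alpha|\varphi(Y_\alpha^*m_\alpha'Y_\alpha x)|.
\end{equation}

\emph{Step 4: the last term is small.} Fix an orthonormal basis $(e_k)$ of $pK$. For the moment we also fix $\alpha$ and drop it from the notation. Let $y_k\in M$ be the entry of $Y$ at $e_k$, and let $m'_{lk}\in M$ be the entries of $m'$. By Lemma~\ref{lma:battery}(1), and since $u\in M_\varphi$, we have $(\sigma_t\otimes\id)(X)=e^{itE}Xe^{-itE}$. As $E$ is bounded, $y_k$ is entire analytic. Setting $z_l=\sigma_{-i}(y_l^*)$, the KMS condition gives
\[
\varphi(Y^*m'Yx)=\sum_{k,l}\varphi(m'_{lk}y_kxz_l)=\sum_{k,l}\ip{y_kxz_l\xi}{(m'_{lk})^*\xi}.
\]
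We have $\sum_{k,l}\|(m'_{lk})^*\xi\|^2=(\varphi\otimes\mathrm{Tr})(m'm'^*)\le(\varphi\otimes\mathrm{Tr})(pqp)$. Therefore
\begin{equation}\label{eq:CS}
|\varphi(Y^*m'Yx)|^2\le(\varphi\otimes\mathrm{Tr})(pqp)\,\Gamma,\qquad\Gamma=\sum_l\|X(xz_l\xi\otimes\beta)\|^2.
\end{equation}

Let $P_\beta$ be the projection onto $\C\beta$. Then
\[
z_l\xi\otimes\beta=P_\beta e^EX^*(\xi\otimes e^{-E}e_l),
\]
so Lemma~\ref{lma:transfer} applies to $\Gamma$ and to $\|z_l\xi\|^2$. In the model $\cF$, the vector corresponding to $z_l\xi$ lies in $\cF_-$ by Lemma~\ref{lma:model}(1), so the one corresponding to $xz_l\xi$ lies in $\cZ$. By Lemma~\ref{lma:model}(2), the operator corresponding to $L^{1/2}X$ is isometric on $\cZ\otimes K$. Using Lemma~\ref{lma:model}(1) once more, we get
\[
\lim\EE\Gamma=\frac{\|x\xi\|^2}L\lim\EE\sum_l\|z_l\xi\|^2.
\]
With $\Delta$ the modular operator of $\varphi$, we have $\|z_l\xi\|=\|\Delta^{-1/2}y_l\xi\|=\|\sigma_{i/2}(y_l)\xi\|$. Hence
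\[
\sum_l\|z_l\xi\|^2\le\|e^{-E/2}X(\xi\otimes e^{E/2}\beta)\|^2\le e^{\|E\|}\|X(\xi\otimes e^{E/2}\beta)\|^2.
\]
Again by Lemma~\ref{lma:model}(2), the expectation of the last expression has limit at most $e^{2\|E\|}/L$. Restoring the index $\alpha$, we obtain
\begin{equation}\label{eq:Gamma}
\lim\EE\sum_\alpha\Gamma_\alpha\le e^{2\|E\|}\|x\xi\|^2/L.
\end{equation}

Since $\sum_\alpha(\varphi\otimes\mathrm{Tr})(pq_\alpha p)\le(2r+1)n$, it follows from \eqref{eq:CS} that the last term of \eqref{eq:local} is at most $\big((2r+1)n\sum_\alpha\Gamma_\alpha\big)^{1/2}$. Insert this and \eqref{eq:local} into \eqref{eq:summed}, take expectations, and pass to the limit. By \eqref{eq:kappa} and \eqref{eq:Gamma}, the number \eqref{eq:lhs} is at most
\[
5\varepsilon+4\Big(\frac{CL}{n^2}\Big)^{1/2}+\frac2{r^{1/2}}+e^{\|E\|}\|x\xi\|\Big(\frac{(2r+1)n}L\Big)^{1/2}.
\]
Take $n=\lceil L^{2/3}\rceil$, and let first $L\to\infty$ and then $r\to\infty$. The left-hand side of \eqref{eq:hyp} is thus at most $(5+2\|a_2\|)\varepsilon$, and $\varepsilon$ was arbitrary.
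\end{proof}

\begin{prop}\label{prop:factor}
The range of $\Phi$ is contained in $\pi(B)''$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the closed convex hull of the pairs of states on $A$ of the form
\[
\big(\ip{\Phi(\cdot)\eta}{\eta},\ \ip{\Phi(\cdot)v\eta}{v\eta}\big),
\]
with $\eta\in H$ a unit vector and $v\in M$ a unitary. This is a metrizable compact convex set. For each of its elements, the two states have the same restriction to $B$. We may thus view $I_b$ as a concave upper semicontinuous function on $\mathcal C$.

We claim that for self-adjoint $b\in B$ and $\varepsilon>0$, the open set $\{I_b<\varepsilon\}$ has dense intersection with the extreme boundary $\partial_e\mathcal C$. Suppose not. Then there is a function $h(\phi_1,\phi_2)=\phi_1(a_1)+\phi_2(a_2)$, with $a_1,a_2\in A$ self-adjoint, such that $\{h>0\}$ meets $\partial_e\mathcal C$ and $I_b\ge\varepsilon$ on the intersection. For $c=\max_{\mathcal C}h/\varepsilon$, the function $I_{cb}-h$ is non-negative on $\partial_e\mathcal C$, and hence on $\mathcal C$. Proposition~\ref{prop:purify} then shows that $h\le0$ on the generating pairs, and so on all of $\mathcal C$. This contradiction proves the claim.

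Let $b$ run over a countable dense set and $\varepsilon$ over the positive rationals. By the Baire category theorem, the pairs whose restriction to $B$ is pure are dense in $\partial_e\mathcal C$. By the pure extension property, the two states in such a pair are equal. It follows that the two states are equal for every element of $\mathcal C$. This means that $v^*\Phi(a)v=\Phi(a)$ for all $a\in A$ and all unitaries $v\in M$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) $\Rightarrow$ (2). Assume first that $A$ is separable. Call a representation $\pi$ of $B$ on a separable Hilbert space \emph{good} if it has an extension with range in $\pi(B)''$. This only depends on the quasi-equivalence class of $\pi$. By Lemma~\ref{lma:sakai}, such an extension is unique, and it equals $\Phi_D$ for every maximal abelian $D\subseteq\pi(B)'$. We show that every $\pi$ is good.

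Suppose that $P=\pi(B)''$ is a factor. If $P$ has type $\mathrm I$, then it is injective and $\pi$ is good. If $P$ has type $\mathrm{II}$, represent it on $L^2(P)q$ for a nonzero finite projection $q\in P$. The commutant is then a $\mathrm{II}_1$ factor whose trace is a vector state. If $P$ has type $\mathrm{III}_\lambda$ with $\lambda>0$, represent it in standard form and apply Theorem~\ref{thm:structure}(1) to the commutant. In both cases $\pi$ is good by Proposition~\ref{prop:factor}.

For the remaining cases we use the following observation. Let $Z\subseteq D\subseteq\pi(B)'$ be von Neumann algebras with $D$ maximal abelian, and disintegrate $\pi=\int^\oplus\pi_t$ over $Z$. If almost every $\pi_t$ is good, then $\Phi_D(A)$ commutes with $Z'\cap\pi(B)'$. Indeed, $D=\int^\oplus D_t$ with $D_t$ maximal abelian in $\pi_t(B)'$ almost everywhere, and $\Phi_D$ is a direct integral of extensions $\Phi_t$ with range in $D_t'$. Hence $\Phi_t$ has range in $\pi_t(B)''$, while $Z'\cap\pi(B)'=\int^\oplus\pi_t(B)'$.

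Suppose that $\pi(B)'$ is a factor of type $\mathrm{III}_0$, and let $Q$ and the unitary $u_0$ be as in Theorem~\ref{thm:structure}(3). A maximal abelian subalgebra $D\subseteq Q$ contains $Z(Q)$, so it is maximal abelian in $\pi(B)'$. The fibers of $\pi$ over $Z(Q)$ are factor representations of type $\mathrm{II}$, so $\Phi_D(A)$ commutes with $Q$. Then $u_0\Phi_D(\cdot)u_0^*$ is another extension of $\pi$ commuting with $D$, and it equals $\Phi_D$ by Lemma~\ref{lma:sakai}. Thus $\Phi_D(A)$ commutes with $\pi(B)'$. All factor representations are therefore good. Applying the observation to the center of $\pi(B)'$, we conclude that every $\pi$ is good.

By a maximality argument, $B^{**}$ is a direct product of algebras $\pi_i(B)''$ with each $\pi_i$ cyclic. Each $\pi_i$ has a unique extension with range in $\pi_i(B)''$, so there is a unique weak expectation. If $A$ is not separable, note that $B$ has the pure extension property in every separable operator system between $B$ and $A$. The resulting weak expectations are compatible by uniqueness, and they define the unique weak expectation on $A$.

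(2) $\Rightarrow$ (1). Let $\chi$ be a pure state of $B$, with GNS representation $\pi_\chi$ on $H_\chi$. A state extension $\phi$ of $\chi$ extends further to a state on a C*-algebra containing $A$. Compressing its GNS representation to $H_\chi$ gives an extension of $\pi_\chi$ from which $\phi$ is recovered as a vector state. Now $\cB(H_\chi)$ is a direct summand of $B^{**}$, and we may replace the corresponding component of $\Theta$ by this extension. The result is again a weak expectation, so $\phi$ is unique.

To prove \eqref{eq:bary}, we may assume that $A$ is separable. Let $\pi=\int^\oplus\pi_\chi\,d\mu(\chi)$. The composition of $\Theta$ with the normal extension of $\pi$ has range in $\pi(B)''$. It is therefore decomposable, and its fibers are the unique extensions of the $\pi_\chi$. Evaluating at the direct integral of the GNS vectors gives \eqref{eq:bary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nuclear}]
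The existence of a weak expectation is equivalent to injectivity of $B\otimes_{\max}C\to A\otimes_{\max}C$ for all $C$ (\cite[Proposition 3.6.6]{BO}). So $A\otimes_{\max}C=A\otimes_{\min}C$ implies $B\otimes_{\max}C=B\otimes_{\min}C$. This gives the statement on nuclearity. The one on the weak expectation property follows by taking $C=C^*(F_\infty)$, by Kirchberg's characterization (see \cite[Chapter 13]{BO}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intrinsic}]
View $B$ inside $\prod_\pi\cB(H_\pi)$, where $\pi$ runs over representatives of the irreducible representations. By hypothesis, $f$ extends linearly to the real span of $P(B)$. This span consists of the self-adjoint finite rank elements of the predual of $\prod_\pi\cB(H_\pi)$, and by the spectral theorem the extension has norm at most $\|f\|_\infty$. So there is a self-adjoint $a\in\prod_\pi\cB(H_\pi)$ with $\chi(a)=f(\chi)$ for every $\chi\in P(B)$, regarded as a vector state.

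Set $A=B+\C a$, and let $\phi$ be a state on $A$ extending $\chi\in P(B)$. The vector states coming from the spaces $H_\pi$ detect positivity in $A$, so $\phi$ is a weak$^*$ limit of convex combinations of them. These combinations define finitely supported measures $\mu_i$ on $P(B)$ whose barycenters converge to $\chi$. Since $\chi$ is extreme, the $\mu_i$ converge to the Dirac measure at $\chi$. As $f$ is bounded and continuous, $\phi(a)=\lim_i\int f\,d\mu_i=f(\chi)$. Thus $B$ has the pure extension property in $A$. By \eqref{eq:bary}, we get $\int f\,d\mu=\psi(\Theta(a))$ whenever $\mu$ has barycenter $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $B=C^*_r(G)$ and $A=C(Y)\rtimes_rG$. Any weak expectation $\Theta$ is a $B$-bimodule map, since $B$ lies in its multiplicative domain. Composing $\Theta$ with the normal extension of the canonical trace would then give a $G$-invariant state on $C(Y)$. So there is no weak expectation, and by Theorem~\ref{thm:main} some pure state $\chi$ of $B$ has two different state extensions. As in the proof of (2) $\Rightarrow$ (1), these yield two different extensions of $\pi_\chi$. Being $B$-bimodule maps, they are equivariant and are determined by their restrictions to $C(Y)$.
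\end{proof}

\begin{proof}[Example~\ref{eg:sharp}]
Let $A=C(\N\cup\{\infty\},M_2)$, and let $B$ consist of the functions which are diagonal at $\infty$. The pure states of $B$ are the vector states at finite points and the two diagonal entries at $\infty$, and each of them extends uniquely. A conditional expectation $A\to B$ would be a bimodule map over $c_0(\N,M_2)$, so it would preserve the value of each function at every finite point. By continuity it would be the identity on $A$, which is impossible.

For the second statement, let $B\subseteq\cB(H)$ be a unital separable C*-algebra generating a $\mathrm{II}_1$ factor on a separable space, and let $A=B+\mathcal K(H)$. No pure state of $B$ dominates a nonzero normal positive functional. Hence every extension of a pure state vanishes on $\mathcal K(H)$, and is unique. On the other hand, a vector state of $B$ is a factor state which has two different extensions: the vector state on $A$, and the one obtained from the quotient map $A\to A/\mathcal K(H)\cong B$.
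\end{proof}

\end{document}
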